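\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\eps{\varepsilon}
\def\Kn{K^{\mathrm{near}}}
\def\Kf{K^{\mathrm{far}}}
\def\ho{\widehat\omega}
\def\m{\mathfrak m}
\def\T{\mathcal T}
\DeclareMathOperator{\diam}{diam}

\title[Fluctuations for Newtonian particles]{Encounter trees, stability, and Gaussian fluctuations for Newtonian particles with sub-Coulomb forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $n$ Newtonian particles in three dimensions with i.i.d.\ initial states and a pair force of size $|x|^{-\alpha}$, for any $\alpha<2$, with neither cutoff nor noise. We determine the trajectories beyond the central limit scale. Each one equals its Vlasov characteristic plus an explicit sum of two-body responses, up to a mean error $O(n^{-1/2-c})$. This gives functional central limit theorems for the empirical measure and for a tagged particle, and the optimal rate $n^{-1/2}$ for the trajectories. We also show that the linearized $n$-particle flow is stable, uniformly in $n$. The initial density need only be bounded and compactly supported, and the results hold as long as the Vlasov characteristics do not refocus. The Coulomb exponent $\alpha=2$ is not reached. The proof rests on a hierarchy of inequalities for trees of close encounters, and on a Lipschitz estimate between distant trajectories.
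\end{abstract}

\maketitle

\section{Introduction}

Consider the deterministic particle system
\begin{align}
\ddot x_i=\frac1n\sum_{j\ne i}K(x_i-x_j),\qquad i=1,\dots,n, \label{newton}
\end{align}
in $\R^3$. The initial states $z_i=(x_i(0),\dot x_i(0))$ are independent with density $\mu_0$. The model case is $K(x)=\pm x/|x|^{\alpha+1}$, where $\alpha=2$ gives the Coulomb and gravitational forces. As $n\to\infty$ one expects the Vlasov equation
\begin{align}
\partial_t\mu+v\cdot\nabla_x\mu+E\cdot\nabla_v\mu=0,\qquad E_t=K*\varrho_t,\quad \varrho_t=\int\mu_t\,dv. \label{vlasov}
\end{align}
Write $X_t(z)$ for the solution of $\ddot X=E_t(X)$ with initial state $z$. The paths $\bar x_i=X(z_i)$ are independent, and propagation of chaos says that $x_i$ is close to $\bar x_i$.

For diffusions with mild interactions, Lacker \cite{Lacker} found the exact size of chaos through a hierarchy which bounds the entropy of $k$ particles by that of $k+1$. He asked whether such a strategy could serve for other dynamics and other quantities, having singular interactions in mind. His argument draws on the Brownian motion attached to each particle. In \eqref{newton} the initial data are the only source of randomness, and a single close encounter can amplify a perturbation by a power of $n$.

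This paper identifies the leading correction to the mean field approximation for \eqref{newton}, for every $\alpha<2$. Informally, we show that
\begin{align}
x_i=\bar x_i+\frac1n\sum_{j\ne i}\xi(z_i,z_j)+O(n^{-1/2-c}), \label{informal}
\end{align}
where $\xi(z,z')$ is the linear response of the characteristic from $z$ to a particle placed at $z'$. The sum is centered given $z_i$ and has size $n^{-1/2}$.

\subsection{Discussion of main results}

The expansion \eqref{informal} is Theorem \ref{th:main}. It holds for positions and velocities, uniformly in time, outside an event of polynomially small probability. The force may be attractive or repulsive, and it need not be odd or a gradient. No derivative of $\mu_0$ is used. The expansion contains the mean field limit, with a rate, and it yields Gaussian fluctuations in path space (Corollaries \ref{co:clt} and \ref{co:tagged}). Theorem \ref{th:stab} shows that the mean sensitivity to initial data stays bounded as $n\to\infty$.

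There are three limitations. First, the Coulomb case remains open. At $\alpha=2$ the mean weight of an encounter, defined below, diverges logarithmically, and the configurations that we exclude are no longer expected to be rare. Second, the Vlasov characteristics must not refocus on $[0,T]$. This holds for all data if $T^2\sup_t\|\nabla E_t\|_\infty<\pi^2$, and for every $T$ if the field disperses fast enough; see Lemma \ref{le:sturm}. Third, we do not obtain the rate $k/n$ of \cite{Lacker} for the $k$-particle marginals.

\subsection{Outline of the proof}

An encounter at distance $b$ and relative speed $u$ amplifies perturbations by about $\lambda=1/(nub^\alpha)$. We attach such a weight to each pair, and to a set of particles we attach the largest product of weights over its spanning trees. For independent particles, the sets of a given size have total mean weight $O(n)$. The task is to prove the same for \eqref{newton}, up to a stopping time. There are three steps.

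The first is a stability estimate between two trajectories which may be far apart. For $\alpha\le2$, the impulses of two encounters at distances $b\le b'$ have difference quotient at most of order $b^{1-\alpha}/b'\le(bb')^{-\alpha/2}$. This is the geometric mean of the two amplifications. Bounds on each trajectory separately therefore control their difference, and no intermediate trajectory has to be examined.

The second is a hierarchy. Call a set $S$ \emph{closed} if the trees attached to it have small total weight. If $S$ is not closed, its weight is bounded by a sum of weights of larger sets, with a small factor for each added particle. It is then enough to estimate closed sets.

The third is a change of variables. Freeze the initial data outside a closed set $S$, and parametrize the data in $S$ by relative positions and velocities at the encounters of a maximal tree. Fixing the relative position at an encounter removes its amplification, and the remaining particles react weakly because $S$ is closed. This makes the parametrization injective. The same estimate shows that its Jacobian has no zero for complex coupling constants in a large disc, and Harnack's inequality then bounds the Jacobian from below.

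\subsection{Related literature}

For smooth forces the mean field limit goes back to Braun and Hepp \cite{BH} and Dobrushin \cite{Dob}. The linear response and the central limit theorem are also in \cite{BH}. Without cutoff or noise, Hauray and Jabin \cite{HJ} treated $\alpha<1$, and named the control of close encounters in the correlated system as the obstacle to going further. Grass \cite{Grass} pushed trajectory methods towards $\alpha=4/3$. Jabin and Wang \cite{JW} covered bounded forces by relative entropy. Bresch, Duerinckx and Jabin \cite{BDJ} covered $K\in L^2_{\mathrm{loc}}$, that is $\alpha<3/2$, by duality.

The closest work is that of Duerinckx and Jabin \cite{DJ}. In three dimensions they reach $\alpha$ up to about $1.67$ and obtain Gaussian fluctuations in the sense of finite-dimensional distributions. They leave tightness in path space open. Nam and Nguyen \cite{NN} obtain the mean field limit for all $\alpha<2$ with a vanishing velocity noise, and pose the removal of the noise and quantitative estimates as open problems. Under our assumptions we settle these three questions. The results of \cite{BDJ,DJ,NN} have advantages of their own: they need no derivative of $K$ and no refocusing condition, though they require regularity of $\mu$.

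For the Coulomb force itself, the limit is known with a cutoff \cite{LP,FP}, and for short times with fixed noise \cite{BJS,FW}. Stability uniformly in $n$ for sub-Coulomb potentials was studied by Barr\'e, Hauray and Jabin \cite{BHJ}, for initial data at Gibbs equilibrium.

Several ideas below are borrowed. Parametrizing trajectories by collision trees is due to Lanford \cite{Lanford}. The gain from integrating over an encounter, and the sorting of encounters by distance and speed, appear in \cite{HJ,Grass,FP}. Bounding a difference quotient by quantities attached to its two endpoints is in the spirit of Crippa and De Lellis \cite{CDL}. Controlling a function through a zero-free disc is standard for partition functions \cite{Barvinok}.

\subsection{Outline of the paper}

Section \ref{se:main} states the results. Section \ref{se:weights} defines the weights and the stopping time. Sections \ref{se:response} and \ref{se:volume} prove the stability estimate and the change of variables. Section \ref{se:prob} shows that the stopping time is rarely reached, and Section \ref{se:fluct} proves the main results.

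\section{Main results}\label{se:main}

\subsection{Notation}

For a $C^1$ path $h$, put $\|h\|=\sup_t(|h(t)|+|\dot h(t)|)$, the time interval being clear from context. Its mean velocity is $h[t,s]=(h(s)-h(t))/(s-t)$, with $h[t,t]=\dot h(t)$. An \emph{edge} is a pair $e=\{i,j\}$ of distinct indices. We write $h_e=h_{ij}=h_i-h_j$, with either orientation when the sign is irrelevant. Constants $C,c>0$ do not depend on $n$, the terms $o(1)$ are uniform in the initial data, and $n$ is taken large.

\subsection{Assumptions}

Fix $T>0$ and $1<\alpha<2$. We assume the following throughout.
\begin{enumerate}[({A}1)]
\item $K$ is $C^2$ on $\R^3\setminus\{0\}$, and $|\nabla^jK(x)|\le C|x|^{-\alpha-j}$ for $j=0,1,2$.
\item $\mu$ is a bounded, compactly supported solution of \eqref{vlasov} on $[0,T]$. The probability density $\mu_0$ is supported in an open ball $\mathcal O\subset\R^6$.
\item (No refocusing.) For $z,z'\in\mathcal O$ and $s,t\in[0,T]$, the path $h=X(z)-X(z')$ satisfies $|h(t)|+|h[t,s]|\ge c|z-z'|$.
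\end{enumerate}
Since $\nabla K$ is locally integrable, $\nabla E_t$ is bounded and uniformly continuous in space, uniformly in $t$. Thus $Z_t=(X_t,\dot X_t)$ is a $C^1$ flow carrying $\mu_0$ to $\mu_t$.

\begin{lemma}\label{le:sturm}
Suppose $\|\nabla E_t\|_\infty\le Q(t)$, where $Q$ is continuous and $\ddot y+Qy=0$ has a positive solution on $[0,T]$. Then \emph{(A3)} holds. Examples are a constant $Q<\pi^2/T^2$, and $Q(t)=\frac14(1+t)^{-2}$ for any $T$.
\end{lemma}
\begin{proof}
We have $\ddot h=Ah$ with $|A|\le Q$. Split $h=h_1+h_2$ into solutions with $h_1(t)=0$ and $\dot h_2(t)=0$. Then $|h_1|''\ge-Q|h_1|$. No nonzero solution of $\ddot y+Qy=0$ vanishes twice, so Sturm comparison gives $|h_1(s)|\ge c|s-t||\dot h(t)|$. Also $|h_2(s)-h(t)|\le C|s-t||h(t)|$. Hence $|\dot h(t)|\le C(|h(t)|+|h[t,s]|)$, and Gronwall's inequality concludes.
\end{proof}

\subsection{Expansion of the trajectories}

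Define an operator $\mathcal K_t$ by
\[
\mathcal K_t\phi(z)=\int\nabla K(X_t(z)-X_t(y))\,\phi(y)\,\mu_0(dy).
\]
The linear response $\xi$ is the solution, with $\xi_0=\dot\xi_0=0$, of
\begin{align}
\ddot\xi_t(z,z')=\nabla E_t(X_t(z))\,\xi_t(z,z')-\mathcal K_t\xi_t(\cdot,z')(z)+K(X_t(z)-X_t(z'))-E_t(X_t(z)). \label{xi}
\end{align}
Lemma \ref{le:xi} shows that it is well defined and centered in $z'$. Set $\eta_i=\frac1n\sum_{j\ne i}\xi(z_i,z_j)$.

\begin{theorem}\label{th:main}
There are an exponent $c>0$, depending only on $\alpha$, and permutation invariant events $\Omega_n$ with $\PP(\Omega_n)\ge1-Cn^{-c}$, such that the following hold. On $\Omega_n$, the system \eqref{newton} has a collision-free solution on $[0,T]$, and $\max_i\|x_i-\bar x_i\|\le n^{-c}$. Moreover,
\begin{align}
\E\big[1_{\Omega_n}\|x_i-\bar x_i-\eta_i\|\big]\le Cn^{-1/2-c},\qquad \E\|\eta_i\|^2\le C/n. \label{mainest}
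\end{align}
\end{theorem}

In particular $\E[1_{\Omega_n}\|x_i-\bar x_i\|]\le Cn^{-1/2}$, as for Lipschitz forces. In the next two statements, the paths may be defined arbitrarily off $\Omega_n$.

\begin{corollary}\label{co:clt}
For $\varphi\in C^2(\R^6)$, the process
\[
\sqrt n\,\Big(\frac1n\sum_{i=1}^n\varphi(x_i(t),\dot x_i(t))-\int\varphi\,d\mu_t\Big),\qquad t\in[0,T],
\]
converges in law in $C([0,T])$ to the centered Gaussian process with the covariance of $\Psi_t(z_1)$, where
\[
\Psi_t(z')=\varphi(Z_t(z'))+\int\nabla\varphi(Z_t(z))\cdot(\xi_t,\dot\xi_t)(z,z')\,\mu_0(dz).
\]
\end{corollary}

\begin{corollary}\label{co:tagged}
The pair $(z_1,\sqrt n(x_1-\bar x_1))$ converges in law in $\R^6\times C([0,T];\R^3)$. Given its first component $z$, the second component of the limit is centered Gaussian, with the covariance of $\xi(z,z_2)$.
\end{corollary}

The rate $n^{-1/2}$ is therefore exact unless $\xi$ vanishes.

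\begin{theorem}\label{th:stab}
On $\Omega_n$, every solution of the linearized system $\ddot h_i=\frac1n\sum_{j\ne i}\nabla K(x_{ij})h_{ij}$ satisfies
\[
\frac1n\sum_{i=1}^n\sup_{t\le T}|h_i(t)|\le C\max_i\big(|h_i(0)|+|\dot h_i(0)|\big).
\]
\end{theorem}

\section{Weights and a stopping time}\label{se:weights}

\subsection{Parameters}

Set
\[
\delta=1-\frac\alpha2,\quad \beta=2-\delta=\alpha+\delta,\quad \gamma=1+\frac\beta2,\quad \theta=n^{-\delta/50},\quad \rho=\theta^{1/4},\quad \eps=\rho^\delta.
\]
Then $n^{-1/100}\le\theta\le\rho\le\eps$. Fix an even integer $k$, depending only on $\alpha$, such that $\eps^{k-1}\le n^{-20}$.

Use a smooth cutoff at scale $\rho$ to write $K=\Kn+\Kf$, with $\Kn=K$ on $\{|x|\le\rho\}$ and $\Kn=0$ on $\{|x|\ge2\rho\}$. For $j\le2$ and $0<|x|\le|x'|$,
\begin{gather}
|\nabla^j\Kf(x)|\le C(|x|+\rho)^{-\alpha-j},\qquad |\Kn(x)|+|x||\nabla\Kn(x)|\le C\eps|x|^{-\beta}, \label{kernel1}\\
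|\Kn(x)-\Kn(x')|\le C\eps|x|^{-\beta}\min\{1,|x-x'|/|x'|\}. \label{kernel2}
\end{gather}
For \eqref{kernel2}, use the gradient bound if $|x-x'|\le|x'|/2$, and the size bound otherwise.

\subsection{Weights}

Fix a horizon $\tau\le T$ up to which the solution exists. For an edge $e=\{i,j\}$, let $u_e=|z_i-z_j|$. Let $b_e=\min_{t\le\tau}|x_e(t)|$, attained at a time $t_e$. Define
\begin{gather*}
w_e(t)=\frac1{n|x_e(t)|^{\beta+1}},\qquad \lambda_e(t)=\frac1{nu_e|x_e(t)|^\beta},\qquad \kappa_e=\int_0^\tau\frac{dt}{n|x_e|^\beta},\\
B_e=\int_0^\tau|x_e|^{-\gamma}dt,\qquad \Lambda_e=\lambda_e(t_e)+\frac{u_eB_e^2}n,\qquad \omega_e=\max\{\Lambda_e,\min(B_e^2/n,\theta)\}.
\end{gather*}
Positions will stay bounded. Hence $\int w_e\le b_e^{-\beta/2}B_e/n$ and $\kappa_e\le CB_e/n$, which give
\begin{align}
\int_0^\tau w_e\,dt\le\Lambda_e,\qquad \kappa_e\le C\sqrt{\Lambda_e/(nu_e)}. \label{basic}
\end{align}
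Call $e$ \emph{strong} if $\Lambda_e>\theta$, which is the same as $\omega_e>\theta$, and \emph{weak} otherwise. Let $\ho_e=\phi(\omega_e)$, where $\phi(s)=s$ for $s\le\theta/2$, $\phi(s)=\theta^{-5}s$ for $s\ge\theta$, and $\phi$ is affine in between.

For a set $V$ of particles, let $\omega(V)$ be the maximum of $\prod_e\omega_e$ over all trees with vertex set $V$. For $V$ disjoint from $S$, define $\omega(V|S)$ in the same way on $S\cup V$, with $S$ identified to one vertex. Define $\ho(V)$ and $\ho(V|S)$ likewise, so that $\ho(S)\ho(V|S)\le\ho(S\cup V)$.

Since $\phi$ is increasing, $\omega$ and $\ho$ have the same \emph{maximal trees}. An edge $g$ outside a maximal tree forms with it a \emph{fundamental cycle}, on which $g$ has the least weight.

\subsection{The stopping time}

Consider the following conditions at horizon $\tau$.
\begin{enumerate}[({G}1)]
\item $\max_i\|x_i-\bar x_i\|\le\rho$.
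\item $\sum_{2\le|V|\le k}\ho(V)\le n/\theta$.
\item $\min\{\Lambda_e/\theta,\ \Lambda_f/(\theta^4nu_e^3)\}\le1$ whenever the edges $e,f$ meet, including $e=f$.
\item $\min_j\lambda_{e_j}(s_j)\cdot\diam\{s_1,\dots,s_m\}\le2T\theta$ for every cycle $e_1,\dots,e_m$ with $3\le m\le k$ and all times $s_j\le\tau$.
\end{enumerate}
Let $\Omega_0$ be the event that they hold at horizon $0$ and that $\mathcal W_1(\frac1n\sum_i\delta_{z_i},\mu_0)\le n^{-1/7}$.

\begin{lemma}\label{le:initial}
$\PP(\Omega_0^c)\le C\theta$.
\end{lemma}
\begin{proof}
The Wasserstein distance has mean at most $Cn^{-1/6}$ by \cite[Theorem 1]{FG}. At horizon $0$, (G1) and (G4) are trivial, and $\omega_e=\lambda_e(0)$.

Given one endpoint of $e$, we have $\E\lambda_e^p\le Cn^{-p}$ for $p\le3/2$. Since $\ho_e\le\lambda_e+C\theta^{-6}\lambda_e^{3/2}$, the conditional mean of $\ho_e$ is at most $C/n$. Integrating out the leaves of each tree, we see that the sum in (G2) has mean at most $Cn$.

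If (G3) fails with $e\ne f$, then $(\lambda_e/\theta)^{1/2}(\lambda_f/(\theta^4nu_e^3))^{3/2}\ge1$. As $|x|^{-\beta/2}|z|^{-5}$ is locally integrable in $z=(x,v)\in\R^6$, the total probability is at most $Cn^{-1/2}\theta^{-7}$. For $e=f$, take the moment of $\lambda_e/(\theta^4nu_e^3)$ of order $p=1+\delta/6$. It is finite because $(\beta+4)p<6$, and it gives total probability at most $Cn^{-\delta/3}\theta^{-5}$.
\end{proof}

From now on we work on $\Omega_0$, and $\tau$ is the largest horizon in $[0,T]$ at which (G1)--(G4) hold. All weights refer to this horizon. The left sides of the conditions are continuous and nondecreasing in the horizon. Also (G2) gives $\Lambda_e\le n/\theta$, and so $b_e\ge n^{-2}$. Hence the solution continues past $\tau$, and if $\tau<T$ then one of the conditions is an equality.

\subsection{Geometry before the stopping time}

\begin{lemma}\label{le:degree}
A connected graph of strong edges has fewer than $k$ vertices. For each $i$, the weak edges at $i$ satisfy $\sum_e\omega_e\le\eps^{-1/4}$.
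\end{lemma}
\begin{proof}
A strong tree with $k$ vertices has $\ho\ge\theta^{-4(k-1)}>n/\theta$, contradicting (G2). Let $\Sigma$ be the second sum, whose terms are at most $1$. If $\Sigma\ge k$, then (G2) applied to stars gives $(\Sigma-k)^{k-1}\le(k-1)!\,n^2$. Thus $\Sigma\le C\eps^{-1/10}$.
\end{proof}

Let $E^n_t(x)=\frac1n\sum_j\Kf(x-x_j(t))$.

\begin{lemma}\label{le:far}
Let $y_j=\bar x_j(t)$ with $t\le T$, or $y_j=x_j(t)$ with $t\le\tau$. Uniformly in $x$,
\begin{gather*}
\frac1n\sum_j(|x-y_j|+\rho)^{-\alpha-1}\le C,\qquad \frac1n\sum_j(|x-y_j|+\rho)^{-\alpha-2}\le C\rho^{1-\alpha},\\
\Big|\frac1n\sum_j\nabla\Kf(x-y_j)-\nabla E_t(x)\Big|\le C\eps.
\end{gather*}
Moreover, the inequality \emph{(G1)} is strict.
\end{lemma}
\begin{proof}
All the summands, and $\Kf$ itself, are $C\rho^{-5}$-Lipschitz. On $\Omega_0$, their averages over the $\bar x_j(t)$ are therefore within $\rho^2$ of their integrals against $\varrho_t$. We also have $|\Kn*\varrho_t|\le C\rho^{1+2\delta}$ and $|\nabla\Kn*\varrho_t|\le C\rho^{2\delta}$. This gives the three bounds for $\bar x_j$. Moving each point by at most $\rho$ preserves the first two, and changes the third average by at most $C\rho^{2-\alpha}\le C\eps$.

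It follows that $|E^n_t(x_i)-E_t(\bar x_i)|\le C\max_j|x_j-\bar x_j|+C\rho\eps$. The weak edges at $i$ give a total near impulse of at most $C\eps\rho\sum_e\int w_e\le C\rho\eps^{3/4}$. Each of the fewer than $k$ strong edges gives at most $C\kappa_e\le C\theta^2$, by \eqref{basic} and (G3). Gronwall's inequality yields $\|x_i-\bar x_i\|\le C\rho\eps^{3/4}<\rho$.
\end{proof}

We will use the following comparison twice. Let $x,x'$ be paths within distance $\rho$ of the characteristics $\bar x,\bar x'$ that have the same initial states. Put $h=x-x'$ and $\bar h=\bar x-\bar x'$. Then, on any interval $[0,t]$ with $t\le\tau$,
\begin{align}
\ddot h=E^n(x)-E^n(x')+r\quad\Longrightarrow\quad\|h-\bar h\|\le o(1)\|\bar h\|+C\int|r|\,dt. \label{compare}
\end{align}
Indeed, $E^n(x)-E^n(x')=Ah$ and $\ddot{\bar h}=\bar A\bar h$, where $A$ and $\bar A$ are averages of $\nabla E^n$ and $\nabla E$ over segments. By Lemma \ref{le:far} and the uniform continuity of $\nabla E$, they are bounded and $|A-\bar A|=o(1)$. Gronwall's inequality gives \eqref{compare}. The same holds for $\ddot h=\nabla E^n(x)h+r$, where $\bar h$ solves $\ddot{\bar h}=\nabla E(\bar x)\bar h$ with the initial state of $h$.

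\begin{lemma}\label{le:straight}
Let $\kappa_e^*$ be the largest $\kappa_f$ over strong edges $f$ meeting $e$, or zero if there is none. Then $\|x_e\|\le C(u_e+\kappa^*_e)$. If $e$ is strong, then for $t\le\tau$,
\begin{gather}
\|x_e\|\le Cu_e,\qquad |x_e(t)|\ge c(b_e+u_e|t-t_e|),\qquad \Lambda_e\le C\lambda_e(t_e), \label{straight1}\\
\lambda_e(t)|t-t_e|+\int_0^\tau w_e(s)|s-t_e|\,ds+\Lambda_e\frac{b_e}{u_e}\le C\theta^2. \label{straight2}
\end{gather}
\end{lemma}
\begin{proof}
Apply \eqref{compare} to $h=x_i-x_j$, where $e=\{i,j\}$. The remainder $r$ consists of the mutual near force of $i$ and $j$, and of the terms $\frac1n[\Kn(x_{il})-\Kn(x_{jl})]$. At each time, estimate such a term by \eqref{kernel2}, and let $f$ be the shorter of its two edges. The bound is $C\eps w_f|x_e|$ if $f$ is weak, and $C\eps|x_f|^{-\beta}/n$ if $f$ is strong. The mutual force obeys the same bounds with $f=e$. By Lemma \ref{le:degree}, $\int|r|\le C\eps^{3/4}\|x_e\|+C\eps\kappa_e^*$. Hence $\|x_e-\bar x_e\|\le o(1)(u_e+\kappa_e^*)$, which proves the first claim.

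Let $e$ be strong, and let $f$ be a strong edge meeting it. By (G3), $\Lambda_f\le\theta^4n\min(u_e,u_f)^3$, and \eqref{basic} gives $\kappa_f\le Cu_e$. So $\|x_e-\bar x_e\|=o(1)u_e$, and (A3) gives $b_e+|x_e[t_e,t]|\ge cu_e$. Since $b_e\le|x_e(t)|$, this proves the lower bound in \eqref{straight1}. It implies $B_e\le Cb_e^{-\beta/2}/u_e$, and hence the bound on $\Lambda_e$.

Each term in \eqref{straight2} is now at most
\[
\frac C{nu_e^2b_e^{\beta-1}}\le\frac C{nu_e^2b_e^{\beta/2}}\le C\sqrt{\frac{\Lambda_e}{nu_e^3}}\le C\theta^2. \qedhere
\]
\end{proof}

\begin{lemma}\label{le:cycle}
Every cycle of strong edges satisfies $\min_e\Lambda_e\cdot\diam\{t_e\}\le C\theta$. If \emph{(G4)} is an equality for some cycle, then its edges are strong and $\min_e\Lambda_e\cdot\diam\{t_e\}\ge c\theta$.
\end{lemma}
\begin{proof}
The first claim follows from (G4), Lemma \ref{le:degree} and \eqref{straight1}. For the second, let $\ell=\diam\{s_j\}\le T$. Then $\lambda_{e_j}(s_j)\ge2T\theta/\ell>\theta$, so the edges are strong. By \eqref{straight2}, $|s_j-t_{e_j}|\le C\theta\ell$. Thus $\diam\{t_e\}\ge\ell/2$.
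\end{proof}

\section{Closed sets and the response of the other particles}\label{se:response}

\subsection{The hierarchy}

\begin{definition}
A nonempty set $S$ is \emph{closed} if
\[
\sum_{V\subset S^c,\ 1\le|V|\le k}\eps^{|V|/2}\,\ho(V|S)\le1.
\]
The empty set is closed by convention. Let $\mathcal S$ be the family of closed sets with $2\le|S|\le3k$.
\end{definition}

An edge with exactly one end in a closed set has $\omega_e<\theta$, because $\eps^{1/2}\theta^{-4}>1$.

\begin{lemma}\label{le:closure}
For $2\le|S_0|\le k$,
\[
\ho(S_0)\le C\sum_{S\in\mathcal S,\ S\supset S_0}\ho(S)+R(S_0),\qquad\text{where } R\ge0\text{ and }\sum_{S_0}R(S_0)\le Cn^{-2}.
\]
\end{lemma}
\begin{proof}
If $S$ is not closed, then $\ho(S)\le\sum_V\eps^{|V|/2}\ho(S\cup V)$. Iterate this from $S_0$, stopping at sets which are closed or have more than $3k$ elements. Each final set is reached in at most $C$ ways. Those of the second kind have at most $4k$ elements and carry a factor at most $\eps^k$.

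A tree with at most $4k$ vertices splits into at most nine edge-disjoint subtrees with at most $k$ vertices each. To see this, root it and take a deepest vertex with at least $k/2$ edges below it. Remove branches at that vertex totalling between $k/2$ and $k-1$ edges, and repeat. By (G2), $\sum_{3k<|S|\le4k}\ho(S)\le Cn^{18}$. Finally $\eps^kn^{18}\le n^{-2}$.
\end{proof}

\subsection{A two-point inequality}

In the rest of this section, fix two initial configurations in $\Omega_0$ which agree outside a set $S$. We assume that $S$ is closed for both and that $|S|\le3k$. The configurations may coincide. Primes denote quantities of the second one, which has its own stopping time. Fix $\bar t\le\min(\tau,\tau')$ and put
\[
w^*_e(t)=\frac1{n\min(|x_e|,|x_e'|)^\beta\max(|x_e|,|x'_e|)}\le w_e(t)+w'_e(t).
\]
Let $\omega_e(t)=\lambda_e(t)$ if $e$ is strong, and $\omega_e(t)=\omega_e$ if $e$ is weak. In both cases $\lambda_e(t)\le\omega_e(t)\le\omega_e$.

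\begin{lemma}\label{le:twopoint}
If $e\not\subset S$, then $w_e^*(t)\le q_e(t)\sqrt{\omega_e(t)\omega_e'(t)}$ on $[0,\bar t]$, for some $q_e\ge0$ with $\int q_e\,dt\le C\log n$.
\end{lemma}
\begin{proof}
By symmetry, consider the times at which $|x_e|\le|x'_e|$. Since $\beta\le2$,
\[
w^*_e\le n^{-1}|x_e|^{-\gamma}|x_e'|^{-\beta/2}.
\]
If $e$ does not meet $S$, then $u_e=u_e'$, and the right side equals both
\[
\frac{u_e}{|x_e|}\sqrt{\lambda_e(t)\lambda_e'(t)}\qquad\text{and}\qquad\frac{|x_e|^{-\gamma}}{B_e}\sqrt{\frac{u_eB_e^2}n\,\lambda'_e(t)}.
\]
If $e$ is strong, use the first form; \eqref{straight1} gives $\int u_e/|x_e|\le C\log n$. If $e$ is weak, use the second.

If $e$ has one end in $S$, then $\omega_e<\theta$, and so $B_e^2/n\le\omega_e=\omega_e(t)$. The right side equals $B_e^{-1}|x_e|^{-\gamma}\sqrt{(B_e^2/n)\,u'_e\lambda'_e(t)}$, and $u_e'\le C$.
\end{proof}

\subsection{Walks}

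A \emph{walk} of length $l\ge1$ is a sequence $\Gamma=(i_0,e_1,i_1,\dots,e_l,i_l)$ with $i_{j-1},i_j\in e_j$ and $i_0,\dots,i_{l-1}\notin S$. We allow $i_{j-1}=i_j$. Put
\[
W(\Gamma)=\eps^{l/2}\sup_{\bar t\ge s_1\ge\dots\ge s_l\ge0}\ \prod_{j=1}^l\omega_{e_j}(s_j)\prod_{j=1}^{l-1}(s_j-s_{j+1}).
\]

\begin{lemma}\label{le:walks}
The sum of $W(\Gamma)$ is
\begin{enumerate}[(i)]
\item at most $C$ over walks that end in $S$;
\item at most $1$ over walks that start at a given vertex and use only weak edges;
\item at most $Cn\theta^4$ over walks that use a strong edge.
\end{enumerate}
\end{lemma}
\begin{proof}
Claim (ii) is a geometric series, by Lemma \ref{le:degree}.

Let $l<k$, and let $V$ be the set of endpoints of the edges of $\Gamma$, so that $|V|\le l+1\le k$. We claim that
\begin{align}
W(\Gamma)\le C\eps^{l/2}\omega(V),\qquad\text{and}\qquad W(\Gamma)\le C\eps^{l/2}\omega(V\setminus S\,|\,S)\ \text{ if }V\cap S\ne\emptyset. \label{decim}
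\end{align}
Fix the times and set $s_0=T+1$ and $s_{l+1}=-1$. Consider the larger product $P=\prod_{j=1}^l\omega_{e_j}(s_j)\prod_{j=0}^l(s_j-s_{j+1})$.

Suppose the multigraph $e_1,\dots,e_l$ contains a cycle, whose times have diameter $\ell$. Then some step $j$ of the cycle has $\omega_{e_j}(s_j)\ell\le C\theta$. This is clear if the cycle has a weak edge. It follows from \eqref{straight2} if the cycle is one strong edge used twice, and from (G4) otherwise. One of the two time gaps $\ell_\pm$ adjacent to step $j$ is at most $\ell$. Hence
\[
\omega_{e_j}(s_j)\,\ell_-\ell_+\le C\theta(\ell_-+\ell_+).
\]
Deleting step $j$ therefore does not decrease $P$, and it keeps the multigraph connected. Repeating this leaves a spanning tree, which proves the first bound in \eqref{decim}. For the second, argue in the same way after identifying $S$ to one vertex. A cycle through that vertex contains a weak edge.

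At most $C$ walks of length $l<k$ have a given $V$, or a given $V\setminus S$. Among these walks, (i) follows from \eqref{decim} and closedness. For (iii), a maximal tree contains an edge of largest weight. So $\omega(V)\le\theta^5\ho(V)$ when $V$ contains a strong edge, and (G2) applies.

Finally, by \eqref{decim} and (G2), the walks of length $k-1$ have total weight at most $C\eps^{(k-1)/2}n/\theta\le n^{-8}$. Shorter walks have total weight at most $n^2$. Cutting a long walk into blocks of length $k-1$ and a remainder, we find that all walks with $l\ge k$ contribute at most $Cn^{-6}$.
\end{proof}

Let $a_{ij}(t)=n^{-1}(|x_{ij}(t)|+\rho)^{-\alpha-1}$. Then $\sum_ja_{ij}\le C$ and $a_{ij}\le\rho^{-3}/n$.

\begin{proposition}\label{pr:response}
Let $h_1,\dots,h_n$ be continuous on $[0,\bar t]$, and let $d\ge0$. Suppose that for $i\notin S$,
\begin{align}
|h_i(t)|\le d+C\int_0^t(t-s)\sum_{j\ne i}\big(\eps^{3/4}w^*_{ij}+a_{ij}\big)\big(|h_i|+|h_j|\big)\,ds. \label{volterra}
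\end{align}
Then $\sum_i\sup_t|h_i|\le C(\rho^{-3}D+nd)$, where $D=\max_{i\in S}\sup_t|h_i|$, and $D=0$ if $S=\emptyset$.
\end{proposition}
\begin{proof}
Let $G(t)=d+\int_0^t\max_i\sum_ja_{ij}|h_j|\,ds$. Gronwall's inequality absorbs the term $\sum_ja_{ij}|h_i|$, leaving
\[
|h_i(t)|\le CG(t)+C\eps^{3/4}\int_0^t(t-s)\sum_{j\ne i}w_{ij}^*\big(|h_i|+|h_j|\big)\,ds,\qquad i\notin S.
\]
Iterate this, stopping whenever an index in $S$ is reached. The series converges, because the kernels are bounded for fixed $n$. Its terms are indexed by the walks from $i$.

By Lemma \ref{le:twopoint} and $C\eps^{3/4}\log n\le\eps^{1/2}$, the iterated integral of a walk $\Gamma$ is at most $T\sqrt{W(\Gamma)W'(\Gamma)}\le T(W(\Gamma)+W'(\Gamma))$. It multiplies $D$ if the walk ends in $S$, and $CG(t)$ otherwise. Lemma \ref{le:walks}, applied to each configuration, gives for all $i$
\[
|h_i(t)|\le p_iD+C(1+r_i)G(t),\qquad \sum_ip_i\le C,\qquad\sum_ir_i\le Cn\theta^4.
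\]
Consequently $\dot G\le C\rho^{-3}D/n+C(1+\rho^{-3}\theta^4)G$. So $G\le C(d+\rho^{-3}D/n)$, and we sum over $i$.
\end{proof}

\section{A change of variables}\label{se:volume}

Fix a set $S$ with at most $3k$ elements, labelled $1,\dots,m$. A \emph{chart} assigns to each $i\in\{2,\dots,m\}$ a parent $\pi(i)<i$, two times $s_i,s_i'\in[0,T]$, and signed measures $\nu_{ij}$ on $[0,T]$, for $j<i$, of total variation at most $1$. Let $\bar t$ be the latest time that the chart involves. For $C^1$ paths $h=(h_i)_{i\in S}$ on $[0,\bar t]$, define
\begin{gather*}
\Xi h=\big(h_1(0),\dot h_1(0),(y_i,p_i)_{i=2}^m\big),\\
y_i=h_i(s_i)-h_{\pi(i)}(s_i),\qquad p_i=h_i[s_i,s_i']+\sum_{j<i}\int\dot h_j\,d\nu_{ij}.
\end{gather*}
Write $\|h\|_S=\max_{i\in S}\|h_i\|$, the norms being taken on $[0,\bar t]$.

Suppose each $\bar h_i$ is the difference of two characteristics starting in $\mathcal O$. Then (A3) and induction on $i$ give
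\begin{align}
\|\bar h\|_S\le C|\Xi\bar h|, \label{meanchart}
\end{align}
uniformly over all charts. Differentiating (A3) gives the same bound for real or complex solutions of $\ddot{\bar h}_i=\nabla E(\bar x_i)\bar h_i$.

Fix a constant $C_*$. Say that the chart \emph{pins} $S$ if, for every strong edge $g\subset S$ and every $h$ with $\Xi h=0$,
\begin{align}
|h_g(t)|\le C_*\big(|t-t_g|+\theta/\Lambda_g\big)\|h\|_S,\qquad t\le\bar t. \label{pin}
\end{align}
Let $\mathcal A\subset\Omega_0$ be the event that $\bar t\le\tau$, that $S$ is closed, and that the chart pins $S$.

\begin{proposition}\label{pr:volume}
Let $(y,p)$ be the coordinates $(y_i,p_i)_{i=2}^m$ of the true paths $(x_i)_{i\in S}$. For every measurable $\Phi\ge0$,
\[
\E[1_{\mathcal A}\Phi(y,p)]\le C\int_{|y|,|p|\le C}\Phi(y,p)\,dy\,dp,
\]
with $C$ independent of the chart.
\end{proposition}
\begin{proof}
Fix the initial data outside $S$. The map $F:(z_i)_{i\in S}\mapsto\Xi x$ is $C^1$ on an open set containing the section of $\mathcal A$, and it is bounded on that section. We show that on this section $F$ is injective and $|\det DF|\ge c$. The claim then follows from the area formula, since $\mu_0$ is bounded.

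\medskip\noindent\textit{Step 1: injectivity.} Take two points of the section with the same image. Put $h=x-x'$ and $\bar h=\bar x-\bar x'$, so that $\Xi h=0$. By (G1), $|\Xi\bar h|\le C\rho$. Then \eqref{meanchart} and (G1) give $\|h_i\|\le C\rho$ for all $i\le n$.

By \eqref{kernel1} and \eqref{kernel2}, $h$ satisfies \eqref{volterra} with $d=0$. Hence $\sum_i\sup_t|h_i|\le C\rho^{-3}\|h\|_S$.

For $i\in S$, write $\ddot h_i=E^n(x_i)-E^n(x_i')+r_i$, where $E^n$ is the far field of the first configuration. There are three contributions to $\int|r_i|\,dt$.
\begin{itemize}
\item The difference of the two far fields gives at most $C\rho^{-6}n^{-1}\|h\|_S$.
\item Edges leaving $S$ are weak for both configurations. By Lemma \ref{le:degree} and \eqref{basic}, their near forces give at most $C\eps(\eps^{-1/4}+\theta\rho^{-3})\|h\|_S$.
\item An edge $g\subset S$ gives at most $C\eps\int(w_g+w_g')|h_g|\,dt\le C\eps\theta\|h\|_S$. In a configuration where $g$ is weak, this follows from \eqref{basic}. Where it is strong, it follows from \eqref{pin}, \eqref{basic} and \eqref{straight2}.
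\end{itemize}
Thus $\int|r_i|=o(1)\|h\|_S$, and \eqref{compare} gives $\|h-\bar h\|_S\le o(1)\|\bar h\|_S$. Now
\[
\|\bar h\|_S\le C|\Xi\bar h|=C|\Xi(\bar h-h)|\le o(1)\|\bar h\|_S.
\]
So $\bar h=0$, and the two points coincide.

\medskip\noindent\textit{Step 2: the Jacobian.} Fix a point of the section. For $\zeta\in\mathbb C$, consider
\[
\ddot h_i=\frac1n\sum_{j\ne i}\big(\nabla\Kf+\zeta\nabla\Kn\big)(x_{ij})\,h_{ij},\qquad 1\le i\le n,
\]
with initial data $\chi\in\mathbb C^{6m}$ on $S$ and zero elsewhere. Let $\mathcal D(\zeta)$ be the determinant of $\chi\mapsto\Xi h$. It is an entire function, and $\mathcal D(1)=\det DF$.

Let $|\zeta|\le R:=\eps^{-1/4}$. Step 1 applies to this linear system, with the two configurations equal and with $\eps^{3/4}$ in place of the prefactor $\eps$. It shows that $\Xi h=0$ forces $\chi=0$. So $\mathcal D$ has no zero in this disc.

For $\zeta=0$, only the first of the three contributions is present, and it does not use $\Xi h=0$. Therefore $|\chi|\le C|\Xi h|$, and $|\mathcal D(0)|\ge c$.

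For an upper bound, apply Proposition \ref{pr:response} with the empty set in place of $S$ and with $d=C|\chi|$. It gives $\sum_i\sup_t|h_i|\le Cn|\chi|$. Since $b_e\ge n^{-2}$, the equation bounds the velocities by $n^C|\chi|$. Hence $|\mathcal D|\le n^{C}$ in the disc.

The function $H=C\log n-\log|\mathcal D|$ is thus nonnegative and harmonic in $\{|\zeta|<R\}$, with $H(0)\le C'\log n$. Harnack's inequality gives
\[
H(1)-H(0)\le\frac{2H(0)}{R-1}=o(1).
\]
Therefore $|\mathcal D(1)|\ge c/2$.
\end{proof}

\section{The stopping time is rarely reached}\label{se:prob}

All expectations in this section are restricted to $\Omega_0$.

\subsection{Weights in chart coordinates}

For an edge $e$, let $J_e=\{t\le\tau:|x_e(t)|\le2b_e\}$. Put $I_e=J_e$ if $e$ is strong, and $I_e=[0,\tau]$ if $e$ is weak. Let $\m$ be Lebesgue measure on $[0,T]$ plus a unit mass at $0$. For $0<u\le C$, define
\[
\psi_u(t,s,y,p)=|y|^{-\delta/2}1_{\{|y|,|p|\le u\}}\times
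\begin{cases}
u\,|y|^{-\gamma}|y+(s-t)p|^{-\gamma}, & s>0,\\
u\,|y|^{-\beta-1}|y-tp|^{-1}, & s=0<t,\\
|y|^{-\beta-1}, & s=t=0.
\end{cases}
\]

\begin{lemma}\label{le:edge}
We have $\int\psi_u\,dy\,dp\,\m(dt)\,\m(ds)\le Cu^3$. If $\|x_e\|\le u$, and either $u\ge1$ or $\Lambda_e\ge\theta$, then
\begin{align}
\ho_e\le\frac Cn\iint1_{\{t\in I_e,\,s\le\tau\}}\,\psi_u\big(t,s,x_e(t),x_e[t,s]\big)\,\m(dt)\,\m(ds). \label{edge1}
\end{align}
If $e$ is strong, then also
\begin{align}
\ho_e\le\frac Cn\int_{I_e}|x_e(t)|^{-3+\delta/2}\,\m(dt). \label{edge2}
\end{align}
\end{lemma}
\begin{proof}
Let $y_\perp$ be the component of $y$ orthogonal to $p$. Then $\int_\R|y+sp|^{-\gamma}ds=C|p|^{-1}|y_\perp|^{1-\gamma}$. The function $|y|^{-\gamma-\delta/2}|y_\perp|^{1-\gamma}$ is locally integrable, since it is homogeneous of degree $-3+\delta/2$ and $\gamma-1<2$. This handles the case $s>0$. For $s=0<t$, use
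\[
u\int_0^T\int_{|p|\le u}\frac{dp\,dt}{|y-tp|}\le Cu^3\log(C/|y|)
\]
and $\beta+1+\delta/2=3-\delta/2$. The last case is immediate.

Under the hypotheses of \eqref{edge1}, $\omega_e\le C\max\{\lambda_e(t_e),uB_e^2/n\}$. We bound each term, recalling that $u_e\ge|x_e(0)|$.

If $0\in J_e$, then $\lambda_e(t_e)\le C|x_e(0)|^{-\beta-1}/n$. Otherwise $J_e$ has length at least $b_e/u$, and
\[
\lambda_e(t_e)\le\frac{Cu}{nu_e}\int_{J_e}|x_e|^{-\beta-1}dt\le\frac{Cu}{n|x_e(0)|}\int_{J_e}|x_e|^{-\beta-1}dt.
\]
Next, $B_e\le C\int_{I_e}|x_e|^{-\gamma}dt$. For a strong edge this holds because \eqref{straight1} gives $B_e\le Cb_e^{-\gamma}\min(\tau,b_e/u_e)$, while $J_e$ has length at least $c\min(\tau,b_e/u_e)$. These bounds prove \eqref{edge1} for $\omega_e$, even without the factor $|y|^{-\delta/2}$.

If $\ho_e\ne\omega_e$, the larger of the two terms is at least $c\theta$. If it is the first, then $nb_e^{\beta+1}\le C/\theta$, so $|x_e|\le n^{-1/5}$ on $J_e$. If it is the second, then $B_e\ge c\sqrt{n\theta}$, and the times with $|x_e|>n^{-1/5}$ contribute only $Tn^{2/5}=o(B_e)$ to $B_e$. In both cases we may restrict to $|y|\le n^{-1/5}$, where $|y|^{-\delta/2}\ge\theta^{-5}$. This proves \eqref{edge1}.

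For a strong edge, $\omega_e\le C\lambda_e(t_e)$ and we may take $u=Cu_e$. The same argument then gives \eqref{edge2}.
\end{proof}

\begin{lemma}\label{le:pins}
Let $\T$ be a maximal tree of $S$. Suppose that, for each $f\in\T$, there is a time $s_f\in I_f\cap[0,\bar t]$ such that $\Xi h=0$ implies $h_f(s_f)=0$. Then the chart pins $S$, provided $C_*$ is large enough.
\end{lemma}
\begin{proof}
Let $g\subset S$ be strong. Every edge $f$ of the path in $\T$ joining its endpoints is strong, with $\Lambda_f\ge\Lambda_g$. Lemma \ref{le:cycle} gives $|t_f-t_g|\le C\theta/\Lambda_g$. Lemma \ref{le:straight} gives
\begin{align}
|s_f-t_f|\le Cb_f/u_f\le C\theta^2/\Lambda_g. \label{times}
\end{align}
Now sum the bounds $|h_f(t)|\le2|t-s_f|\,\|h\|_S$ along the path.
\end{proof}

\subsection{Three moment bounds}

Choose a maximal tree $\T_S$ for each set $S$. For a strong edge $g\subset S$ outside $\T_S$, let $\ell_g$ be the diameter of the times $t_f$ over its fundamental cycle. Given $c_*>0$, call $g$ \emph{late} if $\Lambda_g\ell_g\ge c_*\theta$.

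\begin{proposition}\label{pr:moments}
For every $u>0$,
\begin{gather}
\E\sum_{S\in\mathcal S}\ho(S)\le Cn, \label{mom1}\\
\E\sum_{S\in\mathcal S}\ho(S)\,1_{\{\exists e\subset S:\ \Lambda_e\ge\theta,\ \|x_e\|\le u\}}\le Cnu^3, \label{mom2}\\
\E\sum_{S\in\mathcal S}\ho(S)\sum_{g\subset S\text{ late}}\ho_g\,\ell_g^3\le C. \label{mom3}
\end{gather}
\end{proposition}
\begin{proof}
There are at most $n^m$ sets of size $m$, and at most $C$ trees and distinguished edges in each. So we fix $S$ and a tree $\T$, and work on the event that $S$ is closed and $\T$ is maximal.

For \eqref{mom1}, root $\T$ and list parents before children. Apply \eqref{edge1} to each edge of $\T$, with $u$ a large constant, and move the time integrals outside the expectation. For fixed times, the arguments of the functions $\psi_u$ are the coordinates of a chart, with $p_i=x_i[s_i,s_i']-x_{\pi(i)}[s_i,s'_i]$. The indicators in \eqref{edge1} ensure that $\bar t\le\tau$ and, by Lemma \ref{le:pins}, that the chart pins $S$. Proposition \ref{pr:volume} and Lemma \ref{le:edge} bound the expectation by $Cn^{-(m-1)}$.

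For \eqref{mom2} we may assume $u\le C$. Let $e=\{i,j\}$. If $e$ belongs to some maximal tree, use that tree and apply \eqref{edge1} to $e$ with the given $u$. This gains a factor $u^3$. Otherwise, every edge on the path from $i$ to $j$ in $\T$ has weight greater than $\omega_e\ge\theta$, and is strong. Root $\T$ at $j$, and apply \eqref{edge2} to the edge between $i$ and its parent. As velocity coordinate take $p_i=\dot x_i(s_i)-\dot x_j(s_i)$. It satisfies $|p_i|\le u$, which again gains $u^3$.

For \eqref{mom3}, let $g$ be late. All edges of its fundamental cycle are strong. Apply \eqref{edge2} to each of them, including $g$, and apply \eqref{edge1} to the other edges of $\T$. By \eqref{times}, the integration times on the cycle have diameter at least $\ell_g/2$. So two consecutive edges have times differing by $\Delta\ge c\ell_g$.

Label the cycle so that its edges are $\{1,2\},\dots,\{l-1,l\},\{l,1\}$, with times $\sigma_1,\dots,\sigma_l$ and $\Delta=|\sigma_l-\sigma_{l-1}|$ the largest consecutive difference. For $2\le i\le l$, take $\pi(i)=i-1$ and $s_i=\sigma_{i-1}$. For $2\le i<l$, take $p_i=\dot x_i(s_i)$. Put $y_*=x_1(\sigma_l)-x_l(\sigma_l)$ and
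\[
p_l=-\frac{y_*+y_2+\dots+y_l}{\sigma_l-\sigma_{l-1}}=\sum_{i=1}^l\frac{x_i(\sigma_i)-x_i(\sigma_{i-1})}{\sigma_l-\sigma_{l-1}},\qquad\sigma_0:=\sigma_l.
\]
The last term of the sum is $x_l[\sigma_{l-1},\sigma_l]$. The others are integrals of velocities against measures of total variation at most $1$. So $p_l$ is an admissible coordinate. Attach the remaining vertices along $\T$ as before.

When $\Xi h=0$, the relative displacement vanishes at the chosen time on every edge of the cycle. Hence Lemma \ref{le:pins} applies. In Proposition \ref{pr:volume}, the integral of $|y_*|^{-3+\delta/2}1_{\{|y_*|\le C\}}$ over $p_l$ is $C\Delta^{-3}$, and this cancels $\ell_g^3\le C\Delta^3$. There are now $m$ edges, so the expectation is at most $Cn^{-m}$.
\end{proof}

\subsection{Conclusion}

\begin{proposition}\label{pr:stop}
$\PP(\Omega_0\cap\{\tau<T\})\le C\theta\log n$.
\end{proposition}
\begin{proof}
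By Lemma \ref{le:far}, on this event one of (G2)--(G4) is an equality.

\medskip\noindent\textit{Equality in \emph{(G2)}.} By Lemma \ref{le:closure} and \eqref{mom1}, the left side of (G2) has mean at most $Cn$. So this case has probability at most $C\theta$.

\medskip\noindent\textit{Equality in \emph{(G3)}.} There are edges $e,f$ which meet, with $\Lambda_e\ge\theta$ and $\Lambda_f\ge\theta^4nu_e^3$. We may choose $f$ to maximize $\Lambda_f$ among the edges meeting $e$. Let $u$ be the power of $2$ with
\[
u^3/8<\Lambda_f/(\theta^4n)\le u^3.
\]
Since $\theta\le\Lambda_f\le n/\theta$, there are $O(\log n)$ possible values of $u$, and $nu^3\ge1$. Clearly $u_e\le u$. A strong edge $g$ meeting $e$ has $u_g^3\ge\Lambda_g/n$ by (G3), and so $\kappa_g\le C(\Lambda_g/n)^{1/3}\le Cu$. Lemma \ref{le:straight} gives $\|x_e\|\le Cu$.

The set $S_0=e\cup f$ has $\ho(S_0)\ge\theta^{-5}\Lambda_f\ge nu^3/(8\theta)$. By Lemma \ref{le:closure}, the sum in \eqref{mom2}, with $Cu$ in place of $u$, is at least $cnu^3/\theta$. For each $u$ this has probability at most $C\theta$.

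\medskip\noindent\textit{Equality in \emph{(G4)}.} Let $S_0$ be the vertex set of the cycle, and $\ell$ the diameter of its times $t_e$. By Lemma \ref{le:cycle}, each of its edges has $\Lambda_e\ge c\theta/\ell$ and $\ho_e\ge c\theta^{-4}/\ell\ge1$. As $|S_0|\ge3$, we get $\ho(S_0)\ge c\theta^{-8}\ell^{-2}$.

Let $S\supset S_0$. Our cycle is the sum, modulo $2$, of the fundamental cycles of those of its edges that lie outside $\T_S$. These fundamental cycles cannot be divided into two edge-disjoint groups, because a cycle has no proper nonempty subgraph with even degrees. The time intervals that they span therefore have a connected union, of length at least $\ell$.

Hence some edge $g$ of our cycle has $\ell_g\ge\ell/k$. It is late for a suitable $c_*$, and $\ho_g\ell_g^3\ge c\theta^{-4}\ell^2$. By Lemma \ref{le:closure}, the sum in \eqref{mom3} is at least $c\theta^{-12}$. This has probability at most $C\theta^{12}$.
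\end{proof}

\section{Proofs of the main results}\label{se:fluct}

\subsection{Independent particles and the linear response}

Define $\bar w_e$, $\bar\kappa_e$ and $\bar B_e$ from the paths $\bar x_i$, with horizon $T$. By (A3), the map $z\mapsto(X_t(z),X(z)[t,s])$ has a Lipschitz inverse on $\mathcal O$. So, given one endpoint of $e$, the pair $(\bar x_e(t),\bar x_e[t,s])$ has a bounded density with bounded support. The first computation in Lemma \ref{le:edge} then gives, conditionally on that endpoint,
\begin{align}
\E\bar B_e^2\le C,\qquad \E\bar\kappa_e^2\le Cn^{-2},\qquad \E\int_0^T\bar w_e\,dt\le C/n. \label{ghost}
\end{align}

\begin{lemma}\label{le:xi}
Equation \eqref{xi} has a unique solution with $\int_0^T|\ddot\xi_t|\,dt\in L^2(\mu_0\otimes\mu_0)$. It satisfies
\[
\int\xi_t(z,z')\,\mu_0(dz')=0,\qquad\sup_{t,z'}\|\ddot\xi_t(\cdot,z')\|_{L^{3/2}(\mu_0)}\le C,\qquad \E\|\eta_i\|^2\le C/n.
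\]
\end{lemma}
\begin{proof}
By Schur's test, $\mathcal K_t$ is bounded on every $L^p(\mu_0)$, uniformly in $t$. The source term in \eqref{xi} is centered in $z'$. It is bounded in $L^{3/2}(\mu_0(dz))$, since $\alpha<2$. By \eqref{ghost}, the time integral of its modulus lies in $L^2(\mu_0\otimes\mu_0)$. Picard iteration gives existence, uniqueness and the first two properties.

Given $z_i$, each coordinate of $\dot\xi(z_i,z_j)$ is a difference of two nondecreasing processes, both bounded by $\int_0^T|\ddot\xi_t|\,dt$. For i.i.d.\ nonnegative nondecreasing processes $A^j$, one has
\[
\E\sup_{t\le T}\Big|\sum_{j\le n}(A^j_t-\E A^j_t)\Big|^2\le Cn\,\E(A^1_T)^2.
\]
This is \cite[Theorem 2.14.1]{VW}, applied to a linearly ordered, hence VC-subgraph, class. It gives the bound on $\eta_i$.
\end{proof}

Let $\Omega_n$ be the event that $\Omega_0$ occurs, that $\tau=T$, and that
\begin{align}
\max_i\sum_{j\ne i}\min\Big\{1,\int_0^T\bar w_{ij}\,dt\Big\}\le C\log n. \label{ghostrow}
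\end{align}
By \eqref{ghost} and Chernoff's bound, \eqref{ghostrow} fails with probability at most $1/n$ if $C$ is large. Lemma \ref{le:initial} and Proposition \ref{pr:stop} give $\PP(\Omega_n^c)\le C\theta\log n$.

\subsection{Proof of Theorem \ref{th:stab}}

Apply Proposition \ref{pr:response} with the two configurations equal, with $S=\emptyset$, and with $d=(1+T)\max_i(|h_i(0)|+|\dot h_i(0)|)$. \qed

\subsection{Proof of Theorem \ref{th:main}}

The uniform bound is (G1), so only the first estimate in \eqref{mainest} remains. Put $h_i=x_i-\bar x_i$ and $d_i=h_i-\eta_i$. Subtracting the equations gives
\[
\ddot d_i=\frac1n\sum_{j\ne i}\nabla\Kf(\bar x_{ij})\,d_{ij}+Q_i+N_i+R_i,
\]
where
\begin{align*}
Q_i&=\frac1n\sum_{j\ne i}\big[\Kf(x_{ij})-\Kf(\bar x_{ij})-\nabla\Kf(\bar x_{ij})h_{ij}\big],\\
N_i&=\frac1n\sum_{j\ne i}\big[\Kn(x_{ij})-\Kn(\bar x_{ij})\big],\\
R_i&=\frac1n\sum_{j\ne i}\nabla\Kf(\bar x_{ij})\,\eta_{ij}-\nabla E(\bar x_i)\eta_i+\frac1n\sum_{j\ne i}\mathcal K\xi(\cdot,z_j)(z_i)-\frac1nE(\bar x_i).
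\end{align*}
By Lemma \ref{le:far} and Gronwall's inequality, on $\Omega_n$ we have
\begin{align}
\sum_i\|d_i\|\le C\sum_i\int_0^T\big(|Q_i|+|N_i|+|R_i|\big)\,dt. \label{gron}
\end{align}

\medskip\noindent\textit{Step 1: the Taylor remainder.} By (G1), \eqref{kernel1} and Lemma \ref{le:far},
\[
\sum_i|Q_i|\le C\rho\cdot\rho^{1-\alpha}\sum_i|h_i|\le C\eps\sum_i\|h_i\|.
\]

\medskip\noindent\textit{Step 2: the near forces.} At each time, apply \eqref{kernel2} to the shorter of $x_e$ and $\bar x_e$. Use the Lipschitz bound if this is $x_e$ and $e$ is weak, or if it is $\bar x_e$ and $\int\bar w_e\le1$. Use the size bound otherwise. Lemma \ref{le:degree} and \eqref{ghostrow} give
\[
\sum_i\int_0^T|N_i|\,dt\le C\eps^{3/4}\sum_i\|h_i\|+C\eps\sum_{e\text{ strong}}\kappa_e+C\eps\sum_{e:\,\int\bar w_e>1}\bar\kappa_e.
\]
By \eqref{ghost} and the Cauchy--Schwarz inequality, the last sum has mean at most $Cn^2\cdot n^{-1}\cdot n^{-1/2}=C\sqrt n$.

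A strong edge has $u_e\ge n^{-1/3}$ by (G3), and $\kappa_e\le C\ho_e/\sqrt{nu_e}$ by \eqref{basic}. For $u\ge n^{-1/3}$, Lemma \ref{le:closure}, \eqref{straight1} and \eqref{mom2} show that the sum of $\ho_e$ over strong edges with $u_e\le u$ has mean at most $Cnu^3$ on $\Omega_0$. Summing over dyadic $u\le C$, we get $\E[1_{\Omega_n}\sum_{e\text{ strong}}\kappa_e]\le C\sqrt n$.

\medskip\noindent\textit{Step 3: the linear terms.} Fix $t$. On $\Omega_0$, the terms of $R_i$ that multiply $\eta_i$ total at most $C\eps|\eta_i|$, by Lemma \ref{le:far}.

Split $\mathcal K=\mathcal K^{\mathrm{near}}+\mathcal K^{\mathrm{far}}$ according to the kernel. The first operator has norm at most $C\eps$ on $L^2(\mu_0)$. Given $z_i$, its contribution to $R_i$ is an average of independent centered terms. So that contribution has $L^2$ norm at most $C\eps n^{-1/2}$.

Up to terms of $L^2$ norm at most $C\rho^{-3}/n$, the rest of $R_i$ equals
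\[
-\frac1{n^2}\sum_{l,j}\Big[\nabla\Kf(\bar x_{il})\,\xi(z_l,z_j)-\mathcal K^{\mathrm{far}}\xi(\cdot,z_j)(z_i)\Big],
\]
where $l$ and $j$ are distinct and different from $i$. Given $z_i$, the bracket is centered in each of $z_l$ and $z_j$. Hence this sum also has $L^2$ norm at most $C\rho^{-3}/n$. Altogether, $\E[1_{\Omega_0}|R_i(t)|]\le C\eps n^{-1/2}$.

\medskip
Insert the three steps in \eqref{gron}, and use $\|h_i\|\le\|d_i\|+\|\eta_i\|$ and Lemma \ref{le:xi}. The terms containing $\|d_i\|$ are absorbed by the left side, and exchangeability gives
\[
\E[1_{\Omega_n}\|d_i\|]\le C\eps^{3/4}n^{-1/2}.
\]
This completes the proof. \qed

\subsection{Proofs of Corollaries \ref{co:clt} and \ref{co:tagged}}

Both proofs use one elementary fact. A normalized sum of i.i.d.\ centered paths, whose initial value and Lipschitz constant are square integrable, converges in law in the uniform topology to a Gaussian process. This follows from the finite-dimensional central limit theorem and Kolmogorov's tightness criterion.

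By Lemma \ref{le:xi}, this fact applies to $\sqrt n\,\eta_1$, conditionally on almost every $z_1$. Together with \eqref{mainest}, it proves Corollary \ref{co:tagged}.

For Corollary \ref{co:clt}, put $A_t(z,z')=\nabla\varphi(Z_t(z))\cdot(\xi_t,\dot\xi_t)(z,z')$. On $\Omega_n$, Taylor's formula and (G1) give
\[
\Big|\varphi(x_i,\dot x_i)-\varphi(Z_t(z_i))-\frac1n\sum_{j\ne i}A_t(z_i,z_j)\Big|\le C\|d_i\|+C\rho\|h_i\|.
\]
The right side has mean $o(n^{-1/2})$ on $\Omega_n$.

Let $\widetilde A_t(z,z')=A_t(z,z')-\int A_t(y,z')\,\mu_0(dy)$. This kernel is centered in each variable and vanishes at $t=0$. By Lemma \ref{le:xi}, $\partial_t\widetilde A_t$ is bounded in $L^{3/2}(\mu_0\otimes\mu_0)$. For martingale differences $M_j$, the inequality of \cite{vBE} states that $\E|\sum_jM_j|^{3/2}\le C\sum_j\E|M_j|^{3/2}$. Apply it twice to each of the sums over $i<j$ and over $i>j$, and integrate in time. This gives
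\[
\E\sup_{t\le T}\Big|\frac1{n^2}\sum_{i\ne j}\widetilde A_t(z_i,z_j)\Big|\le Cn^{-2/3}.
\]
The process in the corollary therefore equals $n^{-1/2}\sum_j(\Psi_t(z_j)-\E\Psi_t(z_j))$, up to an error that tends to zero in probability, uniformly in $t$. By Lemma \ref{le:xi}, the paths $t\mapsto\Psi_t(z')$ are uniformly bounded and uniformly Lipschitz on the support of $\mu_0$. The fact above applies. \qed

\begin{thebibliography}{99}

\bibitem{vBE} B. von Bahr and C.-G. Esseen, \emph{Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$}, Ann. Math. Statist. \textbf{36} (1965), 299--303.

\bibitem{BHJ} J. Barr\'e, M. Hauray, and P.-E. Jabin, \emph{Stability of trajectories for $N$-particles dynamics with singular potential}, arXiv:1004.2177.

\bibitem{Barvinok} A. Barvinok, \emph{Combinatorics and complexity of partition functions}, Springer, 2016.

\bibitem{BH} W. Braun and K. Hepp, \emph{The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles}, Comm. Math. Phys. \textbf{56} (1977), 101--113.

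\bibitem{BDJ} D. Bresch, M. Duerinckx, and P.-E. Jabin, \emph{A duality method for mean-field limits with singular interactions}, arXiv:2402.04695.

\bibitem{BJS} D. Bresch, P.-E. Jabin, and J. Soler, \emph{A new approach to the mean-field limit of Vlasov--Fokker--Planck equations}, Anal. PDE \textbf{18} (2025).

\bibitem{CDL} G. Crippa and C. De Lellis, \emph{Estimates and regularity results for the DiPerna--Lions flow}, J. Reine Angew. Math. \textbf{616} (2008), 15--46.

\bibitem{Dob} R. L. Dobrushin, \emph{Vlasov equations}, Funct. Anal. Appl. \textbf{13} (1979), 115--123.

\bibitem{DJ} M. Duerinckx and P.-E. Jabin, \emph{A duality method for mean-field limits with singular interactions: The 2D Vlasov--Poisson equation and fluctuations}, arXiv:2608.04104.

\bibitem{FP} M. Feistl-Held and P. Pickl, \emph{On the mean-field limit for the Vlasov--Poisson system}, arXiv:2504.01471.

\bibitem{FW} X. Feng and Z. Wang, \emph{Modulated Gibbs measure and mean-field limit for 3D Vlasov--Poisson--Fokker--Planck equations}, arXiv:2609.08640.

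\bibitem{FG} N. Fournier and A. Guillin, \emph{On the rate of convergence in Wasserstein distance of the empirical measure}, Probab. Theory Related Fields \textbf{162} (2015), 707--738.

\bibitem{Grass} P. Grass, \emph{Microscopic derivation of Vlasov equations with singular potentials}, arXiv:2105.06509.

\bibitem{HJ} M. Hauray and P.-E. Jabin, \emph{Particle approximation of Vlasov equations with singular forces: Propagation of chaos}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015), 891--940.

\bibitem{JW} P.-E. Jabin and Z. Wang, \emph{Mean field limit and propagation of chaos for Vlasov systems with bounded forces}, J. Funct. Anal. \textbf{271} (2016), 3588--3627.

\bibitem{Lacker} D. Lacker, \emph{Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions}, Probab. Math. Phys. \textbf{4} (2023), 377--432.

\bibitem{Lanford} O. E. Lanford, \emph{Time evolution of large classical systems}, Lecture Notes in Phys. \textbf{38}, Springer, 1975, 1--111.

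\bibitem{LP} D. Lazarovici and P. Pickl, \emph{A mean field limit for the Vlasov--Poisson system}, Arch. Ration. Mech. Anal. \textbf{225} (2017), 1201--1231.

\bibitem{NN} P. T. Nam and T. T. Nguyen, \emph{Propagation of chaos with singular potentials: A weighted duality approach}, arXiv:2611.25687.

\bibitem{VW} A. W. van der Vaart and J. A. Wellner, \emph{Weak convergence and empirical processes}, Springer, 1996.

\end{thebibliography}

\end{document}
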